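\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S.\arabic{lemma}}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\eps}{\varepsilon}

\title{\bf A Dimension-Free Almost Flat Manifold Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The pinching constant in Gromov's theorem on almost flat manifolds must tend to zero as the dimension grows. We show that, as far as the topological type is concerned, the dimension enters only through the holonomy of short loops. Let $M$ be a closed Riemannian manifold with diameter $d$ and sectional curvature $K$, and let $F$ be a finite group of isometries of one tangent space. If $|K|d^{2}\le c|F|^{-2}$ and the holonomy of every loop of length at most $3d$ lies within $c|F|^{-1}$ of $F$, then $M$ is homeomorphic to an infranilmanifold. Here $c>0$ is universal, and the statement fails for every value of $|F|$ if $c$ is replaced by a large constant. In particular, a closed manifold of any dimension is homeomorphic to a nilmanifold once it carries an orthonormal coframe $\omega$ for which $\|\mathrm{d}\omega\|\,d$ is below a universal constant. Both results are deduced from a theorem that assumes no curvature bound.
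\end{abstract}

\noindent{\it Keywords:} escape norm, holonomy, local group, nilmanifold, pinching constant, Rips complex

\section{Introduction}

Almost flat manifolds are the building blocks of collapse with bounded curvature. For example, they are the fibers when a sequence of manifolds collapses to a manifold of lower dimension \citep{Fukaya}, and they are the orbits of the nilpotent structures of \citet{CFG}. Their classification is due to \citet{Gromov} and \citet{Ruh}: for each $n$ there is $\eps(n)>0$ such that a closed Riemannian $n$-manifold with $|K|d^{2}\le\eps(n)$ is diffeomorphic to an infranilmanifold.

Much less is known about the size of the constant. \citet{Gromov} used a tower of exponentials and noted that the true value is unknown. The proof of \citet{BK} gives $\eps(n)=\exp(-\exp(\exp n^{2}))$. \citet{Guzhvina} posed the problem of finding an effective constant, and showed with solvable examples that $\eps(n)=O(n^{-2})$. The theorem has been extended to metric connections with torsion \citep{Ghanaat91}, to mixed curvature bounds \citep{Kapovitch} and to integral bounds \citep{CWY}, and another proof was given by \citet{Rong}. The thresholds in all these works depend on $n$. This is so even for the theorem of \citet{Ghanaat89} on almost closed coframes, where there is no holonomy at all.

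The classical proofs have two stages. The first shows that the holonomies of short loops cluster around a finite group $F$. The second builds a nilpotent structure on the corresponding finite cover. The dimension is used in both, and the known results do not tell whether the second stage really needs it.

In this work, we prove that it does not. We give a threshold that depends only on the order of $F$, and we show that the dependence on $|F|$ is the correct one. When $F$ is trivial the threshold is a universal constant. The conclusion is a homeomorphism with an infranilmanifold. We do not obtain a diffeomorphism, and we do not determine $\eps(n)$ in the absence of a hypothesis on the holonomy.

There are two obstacles to a dimension-free proof. One is that the usual tools, such as packing bounds, elliptic estimates and Gromov--Hausdorff compactness, all carry constants that depend on $n$. The other lies in Gromov's induction, which repeatedly divides the local group of short loops by its shortest element. There are $n$ divisions, and each one worsens the estimates by a constant factor. We add a repair step after each division. It enlarges the quotient and gives it a new norm, in such a way that all the original estimates hold again with the same constants.

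The contributions are threefold. First, we prove an almost flat theorem with a universal constant, under a first-order condition on a single chart. To our knowledge no dimension-free form was known, even for coframes. Second, we find the optimal threshold, up to a universal factor, as a function of the order of the holonomy group. Third, we develop the repair step, which is a statement about local groups and involves no analysis.

Section~\ref{sec:setup} sets out the assumptions and the charts. Section~\ref{sec:results} states the results and describes the argument, and Section~\ref{sec:concl} concludes. The proofs are given in full in the supplementary material that follows the references.

We close with some notation. Manifolds are smooth and connected. The Euclidean norm is $|\cdot|$, the closed ball of radius $s$ about $0$ in $\R^{n}$ is $B_{s}$, and linear and multilinear maps carry the operator norm. In a group we write $x^{y}=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. A constant is \emph{universal} if it depends on nothing, and in particular not on $n$.

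\section{Almost translation charts: Setup and construction}\label{sec:setup}

This section recalls the background, states the geometric assumptions, and converts them into a condition on one chart.

\subsection{Preliminaries}

A \emph{nilmanifold} is the quotient of a simply connected nilpotent Lie group $N$ by a lattice. An \emph{infranilmanifold} is a compact quotient of $N$ by a torsion-free discrete subgroup of $N\rtimes F$, where $F\subset\mathrm{Aut}(N)$ is finite. A manifold is \emph{aspherical} if its universal cover is contractible. We use the following rigidity theorem.

\begin{enumerate}[label=(R)]
\item\label{rigid} A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold. If the group is nilpotent, the manifold is homeomorphic to a nilmanifold.
\end{enumerate}

This is due to \citet{FH} for $n\ne3,4$. It follows from \citet[Section 11.5]{FQ} for $n=4$, and from Perelman's geometrization theorem for $n=3$ \citep[see][]{KL}.

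Let $M$ be a closed Riemannian manifold of diameter $d$, and let $\nabla$ be a metric connection on $TM$, with curvature $\mathcal{R}$ and torsion $\mathcal{T}$. We write $\|\mathcal{R}\|$ and $\|\mathcal{T}\|$ for the maxima of their norms over $M$. For the Levi-Civita connection $\mathcal{T}=0$, and polarization bounds $\|\mathcal{R}\|$ by a universal multiple of $\max|K|$. Parallel transport along a piecewise smooth path $\sigma$ is denoted by $P_{\sigma}$. When $\sigma$ is a loop, $P_{\sigma}$ is its \emph{holonomy}.

\subsection{The assumptions}

Fix a point $p\in M$, a finite subgroup $F\subset O(T_{p}M)$ and a number $\eta>0$. We assume the following.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $\|\mathcal{R}\|d^{2}\le\eta^{2}$ and $\|\mathcal{T}\|d\le\eta$.
\item\label{M2} The holonomy of every loop at $p$ of length at most $3d$ is within $\eta$ of an element of $F$.
\end{enumerate}

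Both conditions are scale invariant. Every infranilmanifold satisfies them, with its own finite group $F$ and with $\eta$ as small as we like. To see this, take the flat connection for which left-invariant fields are parallel, and shrink an $F$-invariant metric along the lower central series as in \citet{Gromov}.

\begin{example}\label{ex:frame}
Let $\omega=(\omega^{1},\dots,\omega^{n})$ be a global orthonormal coframe. The connection that makes $\omega$ parallel is flat, has trivial holonomy, and has torsion $\mathrm{d}\omega$. Hence \ref{M1} and \ref{M2} hold with $F=\{1\}$ whenever $\|\mathrm{d}\omega\|\,d\le\eta$.
\end{example}

\begin{remark}\label{rmk:angle}
For $F=\{1\}$, condition \ref{M2} follows from a fixed bound on longer loops. Suppose that all loops at $p$ of length at most $3\cdot2^{k}d$ have all their rotation angles below $2\pi/3$. If $0\le\alpha<2\pi/3$ and the rotation by $2\alpha$ has angle below $2\pi/3$, then $2\alpha<2\pi/3$. Doubling a loop $k$ times therefore gives \ref{M2} with $\eta=2^{-k}\cdot2\pi/3$. Flat manifolds with holonomy $\Z/3$ show that the angle $2\pi/3$ cannot be allowed.
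\end{remark}

\subsection{Construction of the chart}

An \emph{$\eps$-chart} of a closed $n$-manifold $M$ is a $C^{1}$ local diffeomorphism $\pi$ from a neighborhood of $B_{1/\eps}\subset\R^{n}$ to $M$ with the following properties.

\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\pi(B_{1})=M$.
\item\label{C2} $\|(\mathrm{d}\pi_{y})^{-1}\mathrm{d}\pi_{x}-\mathrm{id}\|\le\eps$ whenever $x,y\in B_{1/\eps}$ and $\pi(x)=\pi(y)$.
\end{enumerate}

Thus $M$ is obtained from a large ball by identifications that are $C^{1}$-close to translations. No metric on $M$ is involved. The exponential map of a finite cover supplies such a chart.

\begin{prop}\label{prop:chart}
For every $\eps\in(0,1)$ there is $c(\eps)>0$, independent of $n$, with the following property. If \ref{M1} and \ref{M2} hold and $\eta|F|\le c(\eps)$, then some connected cover of $M$ of degree at most $|F|$ has an $\eps$-chart.
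\end{prop}

\section{Theoretical results}\label{sec:results}

We first state the result for charts, then its geometric form, and finally its sharpness.

\begin{theorem}\label{thm:chart}
There is a universal $\eps_{0}>0$ such that every closed manifold with an $\eps_{0}$-chart is aspherical and has nilpotent fundamental group. Such a manifold is homeomorphic to a nilmanifold.
\end{theorem}

Nilpotency is the easy part, since the commutator estimate of Zassenhaus and Margulis does not see the dimension. The difficulty is to show that the local deck transformations of the chart survive in $\pi_{1}(M)$ and that there are no higher homotopy groups. At the outset it is not even clear that $M$ cannot be simply connected.

As in \citet{Gromov} and \citet{BK}, the deck transformations form a local group $\Gamma$ whose shortest element is central, and we divide by it repeatedly. Unlike those authors, we do not give the quotients linear coordinates. We keep only a norm on each quotient $Q$ and a homomorphism $\Gamma\to Q$ that is onto up to bounded error. The homomorphism recovers the large-scale geometry of $Q$ from the original Euclidean space, with an additive error. Repeated squaring carries this information down to small scales, where the additive error becomes a small relative one.

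Measuring an element by the time its powers take to leave a given set is the escape norm of Gleason and Yamabe. \citet{BGT} combined it with local groups, ultraproducts and division by the shortest element, and we borrow that framework. Their estimates depend on a doubling constant, which here is exponential in $n$. To compare Rips complexes at different scales we use a midpoint condition of the kind studied by \citet{Zaremsky}, and to return to $M$ we use a center of mass in the manner of \citet{Karcher}.

\begin{theorem}\label{thm:main}
There is a universal $c>0$ such that, if \ref{M1} and \ref{M2} hold and $\eta|F|\le c$, then $M$ is homeomorphic to an infranilmanifold. Moreover, a cover of $M$ of degree at most $|F|$ is homeomorphic to a nilmanifold.
\end{theorem}

By Example~\ref{ex:frame}, a closed manifold with an orthonormal coframe satisfying $\|\mathrm{d}\omega\|\,d\le c$ is homeomorphic to a nilmanifold. By Remark~\ref{rmk:angle}, there is also a universal $L$ with the following property. If $|K|d^{2}\le1/L$ and $M$ is not homeomorphic to a nilmanifold, then through every point there is a loop of length at most $Ld$ that rotates some vector by at least $2\pi/3$.

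The last result shows that $\eta|F|$ is the right quantity in Theorem~\ref{thm:main}. The manifolds are those of \citet{Guzhvina}, up to a change of sign. We add only the computation of their holonomy.

\begin{prop}\label{prop:sharp}
For every integer $k\ge1$ there is a closed Riemannian manifold of dimension $2k+1$ whose fundamental group is not virtually nilpotent, and whose Levi-Civita connection satisfies \ref{M1} and \ref{M2} with $|F|=k$ and $\eta=3/k$.
\end{prop}

\section{Conclusion}\label{sec:concl}

Once the holonomy of short loops is close to a finite group $F$, curvature pinching of order $|F|^{-2}$ forces a closed manifold to be homeomorphic to an infranilmanifold, in every dimension. The product $\eta|F|$ cannot be replaced by a smaller order in $|F|$. Two questions remain. One is whether a universal constant also forces the standard smooth structure. The other is how much pinching is needed to bring the holonomy close to a finite group in the first place.

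\newpage
\begin{center}\Large\bf Supplementary material\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}

\section{Proofs of Propositions~\ref{prop:chart} and \ref{prop:sharp}}

\begin{proof}[Proof of Proposition~\ref{prop:chart}]
Cut a loop at $p$ of length at most $kd$ into $k$ arcs of length at most $d$, and join the cut points to $p$ by shortest paths. By \ref{M2}, its holonomy is within $k\eta$ of $F$.

Suppose first that $F=\{1\}$, and scale so that $d=1/2$. Let $\pi:T_{p}M\to M$ be the exponential map of $\nabla$, and let $P_{x}$ be parallel transport along $\sigma(t)=\pi(tx)$, $0\le t\le1$. For the variation $\pi(t(x+sw))$, the fields $Y=\partial_{s}$ and $W=\nabla_{s}\partial_{t}$ satisfy
\[
\nabla_{t}Y=W+\mathcal{T}(\dot\sigma,Y),\qquad \nabla_{t}W=\mathcal{R}(\dot\sigma,Y)\dot\sigma,\qquad Y(0)=0,\quad W(0)=w.
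\]
In a parallel frame, Gronwall's inequality shows that $\|\mathrm{d}\pi_{x}-P_{x}\|\to0$ as $\eta\to0$, uniformly in $x\in B_{1/\eps}$ and in $n$. For small $\eta$, the map $\pi$ is thus a local diffeomorphism near $B_{1/\eps}$, and shortest paths from $p$ lift to paths of length at most $1$. This is \ref{C1}. If $\pi(x)=\pi(y)$, then $P_{y}^{-1}P_{x}$ is the holonomy of a loop of length at most $2/\eps$. It is within $(4/\eps+1)\eta$ of the identity, so \ref{C2} holds for small $\eta$.

Now let $|F|\ge2$, with $\eta|F|$ small. Distinct elements of $F$ are at distance at least $2\sin(\pi/|F|)\ge4/|F|$. For $q\in M$, consider the isometries $P_{\sigma}f$, where $f\in F$ and $\sigma$ runs from $p$ to $q$ and has length less than $2d$. For any one such $\sigma$, each of these isometries is within $4\eta$ of exactly one element of $P_{\sigma}F$. So they fall into $|F|$ clusters of diameter at most $8\eta$, at mutual distance at least $3/|F|$. Since $\sigma$ can be varied continuously with $q$, the clusters form an $|F|$-sheeted cover of $M$. Let $\hat M$ be the component containing the cluster of the identity at $p$. It is covered by at most $|F|$ balls of radius $d$, so its diameter is at most $2|F|d$.

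Suppose an isometry is within $s$ of a cluster over $q$. It is then within $s+8\eta$ of a member $P_{\sigma}f$ with $\sigma$ shortest. After transport along an arc of length at most $d/2$, it is therefore within $s+8\eta$ of the cluster obtained by lifting the arc. Hence a loop of length at most $6|F|d$ that closes up in $\hat M$ has holonomy within $8\eta(12|F|+2)\le112\eta|F|$ of the identity. So $\hat M$ satisfies \ref{M1} and \ref{M2} with the trivial group and with $112\eta|F|$ in place of $\eta$, and the first case applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $A\in GL_{2k}(\Z)$ be the companion matrix of $x^{2k}-3x^{k}+1$. Its eigenvalues are the distinct numbers $\lambda^{\pm1/k}\zeta$, where $\zeta^{k}=1$ and $\lambda=(3+\sqrt5)/2<e$. For a suitable inner product, $A=Ue^{S}$ with $U$ orthogonal of order $k$, $S$ symmetric, $US=SU$ and $\|S\|<1/k$. The metric $|e^{tS}\mathrm{d}x|^{2}+\mathrm{d}t^{2}$ on $\R^{2k}\times\R$ is invariant under $(x,t)\mapsto(Ax,t-1)$ and under translations by $m^{-1}\Z^{2k}$. For large $m$ the quotient has diameter at most $1$. Its fundamental group $\Z^{2k}\rtimes_{A}\Z$ is not virtually nilpotent, because no nonzero power of $A$ is unipotent.

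If $s_{i}$ are the eigenvalues of $S$, the curvature operator has eigenvalues $-s_{i}s_{j}$ and $-s_{i}^{2}$. So $\|\mathcal{R}\|\le k^{-2}$. Deck transformations multiply the coframe $(e^{tS}\mathrm{d}x,\mathrm{d}t)$ by powers of $U\oplus1$. In this coframe the connection form in the direction $(v,s)$ is the skew map $Sv\wedge\partial_{t}$, of norm at most $|v|/k$. Hence loops of length at most $3$ have holonomy within $3/k$ of the group generated by $U\oplus1$.
\end{proof}

\section{Deck transformations and admissible pairs}

From now on $r$ is a large number, eventually a universal constant, and
\[
\eps=r^{-10},\qquad \kappa=r^{-2},\qquad a=r^{1/2},\qquad b=r^{3/5}.
\]
Let $\pi$ be an $\eps$-chart of $M$, and put $R=1/\eps$.

By \ref{C2}, two lifts of one path in $M$ have speeds that agree up to a factor $1+\eps$. So lifts can be continued as long as they stay in $B_{R}$. Lifting radial segments, we see that each $y\in B_{R/10}$ with $\pi(y)=\pi(0)$ determines a unique continuous map $\gamma:B_{R/2}\to B_{R}$ with $\pi\circ\gamma=\pi$ and $\gamma(0)=y$. Call these maps \emph{deck transformations}, and write $t(\gamma)=\gamma(0)$. Two of them that agree at one point are equal. By \ref{C2}, the displacement $v_{\gamma}(x)=\gamma x-x$ is $\eps$-Lipschitz.

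We only use deck transformations with $|t(\gamma)|\le r^{4}$. The product $\gamma\delta$ is the one with value $\gamma(\delta(0))$ at $0$. It agrees with $\gamma\circ\delta$ on $B_{R/4}$. The inverse $\gamma^{-1}$ is the one whose value at $0$ is the zero of $\gamma$. Put
\[
|\gamma|=\max\{|t(\gamma)|,|t(\gamma^{-1})|\},\qquad\Gamma(s)=\{\gamma:|\gamma|\le s\}.
\]
Then $|t(\gamma)|\le|\gamma|\le(1+2\eps)|t(\gamma)|$. The sets $\Gamma(s)$ are finite, since the fibers of $\pi$ are discrete.

\begin{lemma}\label{lem:deck}
Let $\gamma,\delta\in\Gamma(r^{2})$.
\begin{enumerate}[label=(\roman*)]
\item $|t(\gamma\delta)-t(\gamma)-t(\delta)|\le\eps|\delta|$.
\item $|t(\gamma^{j})-jt(\gamma)|\le\eps j|\gamma|$ if $j\ge1$ and $j|\gamma|\le r^{3}$.
\item $|[\gamma,\delta]|\le r^{-7}|\gamma|$.
\item For each $x\in B_{r^{2}}$ there is $\gamma_{x}$ with $|t(\gamma_{x})-x|\le1+\eps$.
\end{enumerate}
\end{lemma}

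\begin{proof}
The vector in (i) is $v_{\gamma}(t(\delta))-v_{\gamma}(0)$. Next, $\gamma^{i}(\gamma x)-\gamma^{i}(x)$ is within $\eps|v_{\gamma}(x)|$ of $v_{\gamma}(x)$. Summing over $i<j$ gives
\[
|v_{\gamma^{j}}(x)-jv_{\gamma}(x)|\le\eps j|v_{\gamma}(x)|,\qquad x\in B_{r^{2}}.
\]
The case $x=0$ shows inductively that the powers are defined, and it proves (ii).

For (iii), let $\gamma\ne1$ and $j=\lceil1/|t(\gamma)|\rceil$. Compare the last inequality at $x$ and at $0$, and use $|v_{\gamma^{j}}(x)-v_{\gamma^{j}}(0)|\le\eps|x|$. This gives $|v_{\gamma}(x)-t(\gamma)|\le2\eps(|x|+2)|\gamma|$. Hence
\[
|t(\gamma\delta)-t(\delta\gamma)|\le|v_{\gamma}(t(\delta))-t(\gamma)|+|v_{\delta}(t(\gamma))-t(\delta)|\le\eps(2r^{2}+5)|\gamma|.
\]
Applying $(\delta\gamma)^{-1}$ to both points proves (iii). For (iv), choose $y\in B_{1}$ with $\pi(y)=\pi(x)$, and lift the image of the segment from $y$ to $0$, starting at $x$.
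\end{proof}

A \emph{local group} is a set with an identity, an inversion and a partial product, in which the group axioms and the rule $(xy)^{-1}=y^{-1}x^{-1}$ hold whenever the products involved are defined. A map $f$ is \emph{multiplicative} if $f(xy)=f(x)f(y)$ whenever $x$, $y$ and $xy$ lie in its domain.

Let $Q$ be a finite local group with a function $\|\cdot\|:Q\to[0,\infty)$, and write $Q(s)=\{q:\|q\|\le s\}$. Let $\phi:\Gamma(r/2)\to Q$ be multiplicative. We call $(Q,\phi)$ \emph{admissible} if the following hold.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\|q^{-1}\|=\|q\|$, and $\|q\|=0$ exactly when $q=1$. For $q,s\in Q(r)$ the product is defined and $\|qs\|\le1.01(\|q\|+\|s\|)$.
\item\label{A2} If $2^{k}\|q\|\le r$, then $0.99\cdot2^{k}\|q\|\le\|q^{2^{k}}\|\le1.01\cdot2^{k}\|q\|$.
\item\label{A3} $\|[q,s]\|\le\kappa\|q\|$ for $q,s\in Q(r/10)$.
\item\label{A4} $\|\phi(\gamma)\|\le2|\gamma|$. Every $q\in Q(r/10)$ equals $\phi(\gamma)u$ with $|\gamma|\le2\|q\|+2$ and $\|u\|\le2$.
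\item\label{A5} If $\ell=\|q\|\in[a,r/10]$, there is $m\in Q(\ell)$ such that $\|m^{-1}w\|<\ell$ whenever $\|w\|\le\ell$ and $\|q^{-1}w\|\le\ell$.
\end{enumerate}

The pair $(\Gamma(3r),\mathrm{id})$ is admissible by Lemma~\ref{lem:deck}. For \ref{A5}, take $m=\gamma_{t(q)/2}$; the parallelogram law gives $|m^{-1}w|\le0.9\ell$.

By \ref{A1}, words of length at most $8$ in $Q(r/10)$ can be handled as in a group. By \ref{A3}, $\|q^{s}\|\le1.02\|q\|$ for $q,s\in Q(r/10)$. We also have
\begin{equation}\label{eq:powers}
0.9j\|q\|\le\|q^{j}\|\le1.05j\|q\|\qquad\text{if } j\ge1\text{ and } j\|q\|\le r/10.
\end{equation}
The upper bound follows by induction, on writing $j=2^{k}+j'$ with $0\le j'<2^{k}$. The same induction shows that the powers are well defined. For the lower bound, choose $2^{k-1}<j\le2^{k}$ and apply \ref{A1}, \ref{A2} and the upper bound to $q^{2^{k}}=q^{j}q^{2^{k}-j}$.

\section{The quotient step}

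The next lemma is the heart of the proof. Its point is that the quotient is admissible with the same constants and the same $r$.

\begin{lemma}\label{lem:step}
There is a universal $r_{0}$ such that the following holds for $r\ge r_{0}$. Let $(Q,\phi)$ be admissible, let $z$ be a nontrivial element of least norm, and suppose $\|z\|\le10$. Then there are an admissible pair $(Q',\phi')$, with norm $\|\cdot\|'$, and a multiplicative map $\theta:Q(r^{2/3})\to Q'$ with the following properties.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $\|\theta(q)\|'\le3\|q\|$, and $\theta\circ\phi=\phi'$ on $\Gamma(r^{2/3}/2)$.
\item\label{B2} $\theta(q)=1$ if and only if $q=z^{j}$ for some integer $j$ with $|j|\,\|z\|\le r/10$.
\item\label{B3} $Q'(s)\subset\theta(Q(3s))$ for $a\le s\le r^{2/3}/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $r\to\infty$, in arbitrary dimensions. Pass to the ultraproduct along a nonprincipal ultrafilter, keeping the same symbols. By \L o\'s's theorem it suffices to construct an \emph{internal} triple $(Q',\phi',\theta)$ with the required properties, that is, one that is an ultraproduct of such triples.

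In this proof, $x=O(y)$ means that $|x|\le Cy$ for some standard real $C$, and $x=o(y)$ means that this holds for every standard $C>0$. Induction over nonstandard integers is used only for internal statements. An internal function on an internally finite set attains its maximum. So if all its values are $O(1)$, they have a common standard bound.

\medskip\noindent\emph{Step 1: dividing by $z$.}
The sets
\[
\bG=\{\gamma:|\gamma|=O(r)\},\qquad J=\{q:\|q\|=o(r)\},\qquad I=\{q:\|q\|=O(1)\}
\]
are groups, and $I$ is normal in $J$. Let $V$ be the real vector space of vectors of length $O(r)$, modulo vectors of length $O(1)$. By Lemma~\ref{lem:deck}, the map $t$ induces a surjective homomorphism $\bG\to V$.

Write two elements of $J$ as $\phi(\gamma)u$ and $\phi(\delta)w$, as in \ref{A4}. Their commutator is a product of conjugates of $\phi([\gamma,\delta])$, $[\phi(\gamma),w]$, $[u,\phi(\delta)]$ and $[u,w]$. By Lemma~\ref{lem:deck}(iii) and \ref{A3},
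\begin{equation}\label{eq:commJ}
\|[q,s]\|=O(\kappa)\qquad(q,s\in J).
\end{equation}

By \ref{A3} and minimality, $z$ commutes with all of $Q(r/10)$. So $Z=\{z^{j}:|j|\,\|z\|=o(r)\}$ is a central subgroup of $J$. Put $\bar J=J/Z$ and $\bar I=IZ/Z$, and let $N(g)$ be the least norm of a representative of $g\in\bar J$. We claim that
\begin{equation}\label{eq:root}
N(g^{4})\ge1.9\,N(g)\qquad(g\in\bar J).
\end{equation}
Let $w$ be a shortest representative of $g^{4}$. We can choose a representative $q$ of $g$ such that $q^{4}=wz^{j}$ with $|j|\le2$. Then $3.96\|q\|\le1.01(\|w\|+2.02\|z\|)$. If $g\ne1$, then $\|z\|\le\|q\|$, and \eqref{eq:root} follows.

\medskip\noindent\emph{Step 2: vertical elements.}
Call $\gamma\in\Gamma(r/100)$ \emph{vertical} if $\phi(\gamma)=z^{j}u$ with $u\in I$ and $|j|\,\|z\|\le r/20$. By \eqref{eq:powers}, in fact $|j|\,\|z\|\le2.3|\gamma|+O(1)\le r/40$. The class $\psi(\gamma)=\bar u\in\bar I$ is well defined. Within $\Gamma(r/100)$, verticality depends only on the image in $V$ and is preserved by inverses and products. The map $\psi$ is multiplicative.

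Verticality is also preserved by halving. Indeed, let $\phi(\gamma)=z^{j}u$ and $t(\delta)=t(\gamma)/2+O(1)$. Since $z\in I$, the square of $\phi(\delta)z^{-\lfloor j/2\rfloor}$ lies in $I$. By \ref{A2}, so does this element itself.

Let $V'\subset V$ consist of the classes of $2^{k}t(\gamma)$, with $\gamma$ vertical and $k\ge0$ standard. By the above, $V'$ is a subgroup closed under halving, and an element of $\Gamma(r/100)$ is vertical exactly when its image lies in $V'$. Let $\bG'\subset\bG$ be the preimage of $V'$. It is a normal subgroup.

\medskip\noindent\emph{Step 3: enlarging the quotient.}
We need an extension principle. Let $H$ be $\bG$ or $\bG'$, and put $S=H\cap\Gamma(r/100)$. Then every multiplicative map $f$ from $S$ to a group extends uniquely to a homomorphism on $H$.

To prove this, take $\gamma\in H$ and a standard dyadic rational $s\in[0,1]$. Choose $\gamma(s)$ with $t(\gamma(s))=s\,t(\gamma)+O(1)$, where $\gamma(0)=1$, $\gamma(1)=\gamma$, and $\gamma(s)=1$ if $\gamma=1$. These elements lie in $H$. A fine dyadic mesh shows that $H\cap\Gamma(r/1000)$ generates $H$. For the relations, cut each letter in $S$ into four in the same way. It then suffices to consider a sequence $1=\gamma_{0},\gamma_{1},\dots,\gamma_{m}=1$ in $H$ with $|\gamma_{i-1}^{-1}\gamma_{i}|\le r/300$. For neighboring points $s,s'$ of a fine mesh, any two of
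\[
\gamma_{i-1}(s),\quad\gamma_{i}(s),\quad\gamma_{i-1}(s'),\quad\gamma_{i}(s')
\]
differ by an element of $S$. So $\prod_{i}f(\gamma_{i-1}(s)^{-1}\gamma_{i}(s))$ has the same value at $s$ and $s'$. It is trivial at $s=0$, hence at $s=1$. This proves the principle.

Apply it to the automorphisms $u\mapsto\phi(\gamma)u\phi(\gamma)^{-1}$ of $I$, and to $\psi$. We obtain an action $\alpha$ of $\bG$ on $I$, which descends to $\bar I$, and a homomorphism $\psi:\bG'\to\bar I$. For $\gamma\in\bG'$, $\delta\in\bG$ and $g\in\bar I$ we have
\[
\alpha_{\gamma}(g)=\psi(\gamma)g\psi(\gamma)^{-1},\qquad\psi(\delta\gamma\delta^{-1})=\alpha_{\delta}(\psi(\gamma)),
\]
because these identities hold for generators in $\Gamma(r/1000)$. Hence $\{\psi(\gamma)^{-1}\gamma:\gamma\in\bG'\}$ is a normal subgroup of $\bar I\rtimes\bG$ that meets $\bar I$ trivially. Let $G$ be the quotient and $\Phi:\bG\to G$ the natural map. Then $\bar I\subset G$, and $G/\bar I=V/V'$. The latter group has no $2$-torsion, since $V'$ is closed under halving.

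On the subgroup of $\bar I\rtimes\bG$ where $|\gamma|=o(r)$, the natural surjection to $\bar J$ has the same kernel as the map to $G$. We may therefore regard $\bar J$ as a subgroup of $G$. Each $\alpha_{\gamma}$ is a composition of a standard number of conjugations by elements of $Q(r/50)$. So $\|\alpha_{\gamma}(u)\|=O(\|u\|)$ and $\|u^{-1}\alpha_{\gamma}(u)\|=O(\kappa)$ for $u\in I$. The argument for \eqref{eq:commJ} now gives
\begin{equation}\label{eq:commG}
[g,h]\in\bar I\quad\text{and}\quad N([g,h])=O(\kappa)\qquad(g,h\in G).
\end{equation}

By \ref{A4}, $G$ is the union, over standard $A\ge1$, of the sets
\[
G_{A}=\{\Phi(\gamma)\bar u:|\gamma|\le Ar,\ \|u\|\le2\}.
\]
We check that each $G_{A}$ is an internally finite set on which the group operations are internal. It is enough to show that $\alpha_{\gamma}(u)$ and the relation $\Phi(\gamma)=\bar u$ are internal in the range $|\gamma|\le Ar$, $\|u\|\le A$, for every standard $A$. Fix a standard $k$ with $4^{k}\ge1000A$, and write $\gamma=\delta^{4^{k}}\beta$ with $\delta=\gamma_{4^{-k}t(\gamma)}$. Then $|\beta|\le2\cdot4^{k}$, and $\alpha_{\gamma}$ is an explicit composition of $4^{k}+1$ conjugations. Moreover, $\Phi(\gamma)=\bar u$ holds exactly when $\delta$ is vertical and $\bar u=\psi(\delta)^{4^{k}}\psi(\beta)$. In that case \eqref{eq:root} bounds $N(\psi(\delta))$ by a standard constant $C_{A}$. So the relation says that, for some $w\in Q(C_{A})$, both $\phi(\delta)w^{-1}$ and $u^{-1}w^{4^{k}}\phi(\beta)$ have the form $z^{j}$ with $|j|\,\|z\|\le r/20$. This is an internal condition.

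\medskip\noindent\emph{Step 4: the new norm.}
For $g\in G$, let $D(g)$ be the least $|\gamma|$ such that $g$ or $g^{-1}$ equals $\Phi(\gamma)\bar u$ with $\|u\|\le2$. Say that a vector $x$ \emph{represents} $g$ if the two have the same image in $V/V'$. By Lemma~\ref{lem:deck}(iv) and \ref{A4},
\begin{equation}\label{eq:D}
D(g)\le|x|+O(1)\ \text{ for all } x \text{ representing } g,\qquad |x|\le D(g)\ \text{ for some such } x.
\end{equation}
Since $V/V'$ has no $2$-torsion, it follows that
\begin{equation}\label{eq:Dadd}
D(gh)\le D(g)+D(h)+O(1),\qquad D(g^{2})=2D(g)+O(1).
\end{equation}
Also, $g\in\bar J$ exactly when $D(g)=o(r)$, and in that case
\begin{equation}\label{eq:DN}
D(g)\le2N(g)+2,\qquad N(g)\le2.1D(g)+3.
\end{equation}

For $g\ne1$, let $i(g)$ be the least integer $i\ge0$, possibly nonstandard, with $D(g^{2^{i}})\ge a$. It exists by \eqref{eq:root} and \eqref{eq:DN}. Define
\[
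\|g\|'=2^{-i(g)}D\bigl(g^{2^{i(g)}}\bigr),\qquad\|1\|'=0.
\]
Thus $2^{i(g)}\|g\|'\ge a$, and $2^{i(g)}\|g\|'\le2a+O(1)$ if $i(g)\ge1$.

Let $C$ be a standard bound for $|D(g^{2})-2D(g)|$ on $G_{100}$. While the repeated squares of $g$ stay in $G_{100}$, the numbers $2^{-k}D(g^{2^{k}})$ change by at most $C2^{-k-1}$ from $k$ to $k+1$. They therefore differ from $\|g\|'$ by at most $C2^{-\min(k,i(g))}$. Since $2^{-i(g)}\le\|g\|'/a$, we get
\begin{equation}\label{eq:star}
D\bigl(g^{2^{k}}\bigr)=(1+o(1))\,2^{k}\|g\|'+O(1),
\end{equation}
uniformly in $g$ and $k$, provided $g^{2^{l}}\in G_{100}$ for all $l\le k$. By induction, this proviso holds if $2^{k}\|g\|'\le10r$.

For a nontrivial $q\in J$, take the least $k\ge0$ with $2^{k}\|q\|\ge a$, and apply \eqref{eq:star}, \eqref{eq:DN} and \ref{A2}. Argue in the same way for $\gamma\in\Gamma(r/2)$, using $D(\Phi(\gamma^{2^{l}}))\le|\gamma^{2^{l}}|$. This gives
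\begin{equation}\label{eq:compare}
\|\bar q\|'\le3\|q\|,\qquad\|\Phi(\gamma)\|'\le2|\gamma|.
\end{equation}

\medskip\noindent\emph{Step 5: powers of a product.}
Suppose that $2^{k}\|g\|'$ and $2^{k}\|h\|'$ are $O(a)$. We claim that
\begin{equation}\label{eq:product}
(gh)^{2^{l}}=g^{2^{l}}h^{2^{l}}\bar e_{l}\quad\text{with}\quad\|e_{l}\|=O(\kappa)\qquad(0\le l\le k).
\end{equation}
For $q,s\in J$ and $c=[q,s]$ we have $[q^{2},s]=c^{q}c=c^{2}[c,q]^{c}$. By \ref{A1}--\ref{A3},
\[
1.98\|c\|\le1.01\bigl(\|[q^{2},s]\|+1.02\kappa\|c\|\bigr).
\]
So $\|[q^{2},s]\|\ge1.9\|[q,s]\|$. By symmetry, $\|[q^{2},s^{2}]\|\ge3.6\|[q,s]\|$.

Let $q_{l}$ and $s_{l}$ be shortest representatives of $g^{2^{l}}$ and $h^{2^{l}}$. Their norms are $O(a)$, by \eqref{eq:star} and \eqref{eq:DN}. Commutators do not depend on the choice of representatives, since $Z$ is central. So \eqref{eq:commJ} gives
\[
\|[q_{l},s_{l}]\|\le3.6^{\,l-k}\|[q_{k},s_{k}]\|=3.6^{\,l-k}\,O(\kappa).
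\]
Put $e_{0}=1$ and $e_{l+1}=[s_{l},q_{l}]^{s_{l}}\,e_{l}^{q_{l}s_{l}}\,e_{l}$. The identity $(qse)^{2}=q^{2}s^{2}[s,q]^{s}e^{qs}e$ yields the equality in \eqref{eq:product}. Moreover,
\[
\|e_{l+1}\|\le2.1\|e_{l}\|+1.1\|[q_{l},s_{l}]\|.
\]
Since $2.1<3.6$, summing a geometric series gives $\|e_{l}\|=O(\kappa)$.

\medskip\noindent\emph{Step 6: verification.}
Let $Q'=\{g\in G:D(g)\le4r\}$, let $\phi'$ be the restriction of $\Phi$, and let $\theta(q)=\bar q$. These are internal by Step 3. Property \ref{B1} follows from \eqref{eq:compare}, property \ref{B2} from \eqref{eq:powers}, and property \ref{B3} from \eqref{eq:DN} and \eqref{eq:star} with $k=0$. It remains to check admissibility.

\ref{A1}. Only the inequality needs proof. Let $g,h\in Q'(r)$ not both be trivial, and let $k$ be the value of $i(\cdot)$ at the one of larger norm. Then $2^{k}(\|g\|'+\|h\|')\ge a$. By \eqref{eq:Dadd}, together with \eqref{eq:product} if $k\ge1$,
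\[
D\bigl((gh)^{2^{l}}\bigr)\le D\bigl(g^{2^{l}}\bigr)+D\bigl(h^{2^{l}}\bigr)+O(1)\qquad(l\le k).
\]
So $gh\in Q'$, and \eqref{eq:star} gives $\|gh\|'\le(1+o(1))(\|g\|'+\|h\|')$.

\ref{A2}. For $k\le i(g)$ we have $\|g^{2^{k}}\|'=2^{k}\|g\|'$ by definition. For larger $k$ we have $\|g^{2^{k}}\|'=D(g^{2^{k}})$, and \eqref{eq:star} applies.

\ref{A3}. Let $g\ne1$ and $k=i(g)$. We show that $N([g,h]^{2^{l}})=O(\kappa)$ for all $l\le k$. If $k=0$, this is \eqref{eq:commG}. If $k\ge1$, then $(g^{h})^{2^{l}}=g^{2^{l}}[g^{2^{l}},h]$, so $2^{k}\|g^{h}\|'=O(a)$ by \eqref{eq:star}. Applying \eqref{eq:product} to $g^{-1}$ and $g^{h}$ gives $[g,h]^{2^{l}}=[g^{2^{l}},h]\bar e_{l}$, and \eqref{eq:commG} again gives the bound. Hence either $[g,h]=1$ or $i([g,h])>k$. By \eqref{eq:compare},
\[
2^{k}\|[g,h]\|'=\bigl\|[g,h]^{2^{k}}\bigr\|'=O(\kappa)\le\kappa a\le2^{k}\kappa\|g\|'.
\]

\ref{A4}. The bound on $\phi'$ is in \eqref{eq:compare}. For the decomposition, first let $g\in\bar I$. Choose $k$ with $a\le2^{k}<2a$. By \eqref{eq:D} and \eqref{eq:star}, some $x$ with $|x|\le2^{k}(\|g\|'+o(1))$ represents $g^{2^{k}}$. Put $\gamma=\gamma_{2^{-k}x}$ and $u=\Phi(\gamma)^{-1}g$. Then $|\gamma|\le\|g\|'+2$. By \eqref{eq:product} and Lemma~\ref{lem:deck}(ii), $u^{2^{k}}$ is represented by $x-2^{k}t(\gamma)$, which has length at most $(1+\eps)2^{k}$. So $\|u\|'\le1+o(1)$ by \eqref{eq:star}.

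If $g\notin\bar I$, then $D(g)$ is infinite. Write $g=\Phi(\delta)g_{1}$ with $g_{1}\in\bar I$ and $|\delta|\le D(g)+O(1)$. Decompose $g_{1}=\Phi(\gamma)u$ as above. Then $|\delta\gamma|\le D(g)+O(1)\le2\|g\|'$.

\ref{A5}. Let $\ell=\|g\|'\in[a,r/10]$. Choose $x$ representing $g$ with $|x|\le D(g)$, and put $m=\Phi(\gamma_{x/2})$. Then $\|m\|'\le(1/2+o(1))\ell$. Given $w$ as in \ref{A5}, let $y$ and $y'$ represent $w$ and $g^{-1}w$, with lengths at most $(1+o(1))\ell$. The vector $y-y'$ represents $g$, so $|y-y'|\ge(1-o(1))\ell$. Since $V/V'$ has no $2$-torsion, $(y+y')/2$ represents $m^{-1}w$. The parallelogram law gives $\|m^{-1}w\|'\le(\sqrt3/2+o(1))\ell<\ell$.
\end{proof}

\section{The tower of quotients}

Fix a sufficiently large universal $r\ge r_{0}$. Ultraproducts play no further role, and $O(\cdot)$ now hides universal constants that do not depend on $r$. Start from $(Q_{0},\phi_{0})=(\Gamma(3r),\mathrm{id})$. As long as $Q_{k}(10)\ne\{1\}$, Lemma~\ref{lem:step} produces $z_{k}$, $\theta_{k}$ and $(Q_{k+1},\phi_{k+1})$. For $q\in Q_{i}$ and $k\ge i$, let $q^{(k)}\in Q_{k}$ be its image under the successive maps $\theta$, when this is defined.

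\begin{lemma}\label{lem:tower}
If $q\in Q_{i}(3b)$, then every $q^{(k)}$ is defined and has norm at most $5\|q\|+25$. The tower is finite, and its last term $Q_{m}$ satisfies $Q_{m}(r/10)=\{1\}$.
\end{lemma}

\begin{proof}
We first show by induction on $k$ that $\|u^{(k)}\|\le20$ for all $u\in Q_{i}(2)$. By \ref{A2} and \ref{A4}, each such $u$ satisfies a relation $u^{4}=\phi_{i}(\gamma)u'$ with $|\gamma|\le19$ and $u'\in Q_{i}(2)$. If the bound holds up to $k$, these relations persist in $Q_{k+1}$. Let $A\le60$ be the largest value of $\|u^{(k+1)}\|$. For a maximizing $u$, the relation gives $3.96A\le1.01(38+A)$. So $A\le20$.

Now write $q=\phi_{i}(\gamma)u$ as in \ref{A4}. By \ref{B1} and induction, $q^{(k)}=\phi_{k}(\gamma)u^{(k)}$. Its norm is at most $1.01(4\|q\|+24)$, which proves the first assertion.

For each $z_{i}$, choose a power with norm between $100$ and $210$, and write it as $\phi_{i}(\delta_{i})u_{i}$ with $\delta_{i}\in\Gamma(422)$ and $\|u_{i}\|\le2$. Then $\|\phi_{i}(\delta_{i})\|>90$. For $k>i$, however, $\phi_{k}(\delta_{i})$ is the inverse of $u_{i}^{(k)}$ and has norm at most $20$. So the $\delta_{i}$ are distinct elements of a finite set, and the tower ends.

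Since $Q_{m}(10)=\{1\}$, the map $\phi_{m}$ is trivial on $\Gamma(4)$. Applying Lemma~\ref{lem:deck}(iv) along segments shows that it is trivial on $\Gamma(r/4)$. The last assertion now follows from \ref{A4}.
\end{proof}

We next attach a group to an admissible pair $(Q,\phi)$. For $\ell\in[a,r/10]$, consider the group with generators $\langle q\rangle$, $q\in Q(\ell)$, and relations $\langle q\rangle\langle s\rangle=\langle qs\rangle$ for $q,s,qs\in Q(\ell)$.

\begin{lemma}\label{lem:scales}
This group, denoted by $\Lambda$, does not depend on $\ell$. Suppose that $Q(b)$ injects into $\Lambda$. Put $\rho(x,y)=\|x^{-1}y\|$ if $x^{-1}y\in Q(b)$, and $\rho(x,y)=\infty$ otherwise. Let $X_{\ell}$ be the Rips complex whose simplices are the finite subsets of $\Lambda$ of $\rho$-diameter at most $\ell$. Then $X_{a}\subset X_{\ell}$ is a homotopy equivalence for $a\le\ell\le b/10$.
\end{lemma}

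\begin{proof}
Raise $\ell$ through the finitely many values of the norm above $a$. View each relation as a triangle with vertices $1,q,qs$, up to translation. An element of norm $\ell$ differs from its inverse, by \ref{A2}. From each such pair choose one element $q$, and choose $m$ for it as in \ref{A5}. Taking $w=1$ and $w=q$ shows that $m$ and $m^{-1}q$ have norm less than $\ell$. So the triangle $(1,m,q)$ expresses the new generator through old ones. Any other triangle $(1,q,w)$ with sides at most $\ell$ follows from this one and from $(1,m,w)$ and $(m,q,w)$. The last two have fewer sides of length $\ell$ than $(1,q,w)$. By induction on the number of such sides, the group is unchanged.

For the complexes, add the edges of length $\ell$ one at a time, always taking the flag complex. When the edge from $x$ to $xq$ is added, the common neighbors of its endpoints span a cone $L$ with apex $xm$, by \ref{A5}. We attach the join of the edge with $L$ along the suspension of $L$. Both are contractible, so the inclusion is a homotopy equivalence. The same holds for the increasing union over the countably many edges.
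\end{proof}

Let $\Lambda_{k}$ be the group attached to $Q_{k}$. By Lemma~\ref{lem:scales} and \ref{B1}, $\theta_{k}$ induces a homomorphism $\Lambda_{k}\to\Lambda_{k+1}$.

\begin{lemma}\label{lem:global}
For each $k$, the group $\Lambda_{k}$ is nilpotent, $Q_{k}(b)$ injects into it, and its Rips complexes $X_{\ell}$, $a\le\ell\le b/10$, are contractible.
\end{lemma}

\begin{proof}
We use downward induction on $k$, and prove along the way that $z_{k}$ has infinite order in $\Lambda_{k}$. The last group is trivial by Lemma~\ref{lem:tower}. For the inductive step, write $Q,\Lambda,z,\theta$ for the objects at level $k$, and $Q',\Lambda'$ for those at level $k+1$. Let $X'$ be the Rips complex of $\Lambda'$ at scale $3a$. It is contractible by induction.

\medskip\noindent\emph{The central extension.}
By \ref{B3}, choose for each $g\in Q'(3a)$ a lift $\sigma(g)\in Q(9a)$, with $\sigma(1)=1$. If $g,h,gh\in Q'(3a)$, then by \ref{B2} and \eqref{eq:powers},
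\[
\sigma(g)\sigma(h)=\sigma(gh)z^{c(g,h)}
\]
for a unique integer $c(g,h)$ with $|c(g,h)|\,\|z\|\le r/20$. The element $z$ is central in $\Lambda$. The map $\sigma$ defines a homomorphism $\Lambda'\to\Lambda/\langle z\rangle$ that is inverse to the one induced by $\theta$. In particular, $\Lambda$ is nilpotent.

By associativity, $(v_{0},v_{1},v_{2})\mapsto c(v_{0}^{-1}v_{1},v_{1}^{-1}v_{2})$ is a $\Lambda'$-invariant cocycle on the ordered chain complex of $X'$. That complex is a free resolution of $\Z$ over $\Z\Lambda'$, contained in the standard resolution. The inclusion induces an isomorphism on the cohomology of invariant cochains \citep[Chapter I]{Brown}. Invariant $1$-cochains extend to the standard resolution. Hence $c$ itself extends to a $2$-cocycle of the group $\Lambda'$. Let $E=\Lambda'\times\Z$ be the corresponding central extension \citep[Chapter IV]{Brown}. Each $q\in Q(a)$ has the form $\sigma(\theta(q))z^{j}$, and $q\mapsto(\theta(q),j)$ is multiplicative. It defines a homomorphism $\Lambda\to E$ that sends $z$ to a generator of $\Z$. So $z$ has infinite order.

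\medskip\noindent\emph{Injectivity.}
Let $1\ne q\in Q(3b)$. By Lemma~\ref{lem:tower}, there is a last level $l\ge k$ at which $q^{(l)}\ne1$. By \ref{B2}, $q^{(l)}$ is a nonzero power of $z_{l}$, so it is nontrivial in $\Lambda_{l}$. Hence $q$ is nontrivial in $\Lambda$, and $Q(b)$ injects.

\medskip\noindent\emph{Contractibility.}
Write $\bar x\in\Lambda'$ for the image of $x\in\Lambda$. Choose $\tau:\Lambda\to\R$ with $\tau(xz)=\tau(x)+\|z\|$. For each ordered pair $v,w$ of equal or adjacent vertices of $X'$, choose lifts $x,y$ with $\rho(x,y)\le9a$, and put $\beta(v,w)=\tau(y)-\tau(x)$. For arbitrary lifts $x,y$ of such a pair we then have
\begin{equation}\label{eq:height}
\rho(x,y)=O(a)\quad\Longleftrightarrow\quad\tau(y)-\tau(x)-\beta(v,w)=O(a).
\end{equation}
Indeed, $x^{-1}y=qz^{j}$, where $q\in Q(9a)$ and $j\|z\|$ is the expression on the right. The implication from right to left follows from \eqref{eq:powers}. Conversely, suppose $\rho(x,y)=O(a)$. Then $q^{-1}x^{-1}y$ is an element of $Q$ of norm $O(a)$ that is trivial in $\Lambda'$, hence in $Q'$. By \ref{B2} and \eqref{eq:powers}, it equals $z^{j'}$ with $|j'|\,\|z\|=O(a)$. Since $z$ has infinite order, $j=j'$.

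It follows from \eqref{eq:height} that $\beta(u,v)+\beta(v,w)-\beta(u,w)=O(a)$ for vertices $u,v,w$ of one simplex. For a vertex $v$ of $X'$, let $\xi_{v}:\R\to X_{a}$ be the piecewise linear path through the lifts of $v$ with $\xi_{v}(\tau(x))=x$. Define $f:X_{a}\to X'\times\R$, and a map $g$ on $X'\times\R$, by
\begin{align*}
f\Bigl(\sum_{i}\mu_{i}x_{i}\Bigr)&=\Bigl(\sum_{i}\mu_{i}\bar x_{i},\ \sum_{i}\mu_{i}\tau(x_{i})\Bigr),\\
g\Bigl(\sum_{v}\mu_{v}v,\ s\Bigr)&=\sum_{v}\mu_{v}\,\xi_{v}(s_{v}),\qquad s_{v}=s+\sum_{u}\mu_{u}\beta(u,v).
\end{align*}
We have $s_{w}-s_{v}=\beta(v,w)+O(a)$. By \eqref{eq:height}, $g$ is a continuous map into $X_{Ca}$ for a universal $C$. At the point $f(\sum\mu_{i}x_{i})$ we have $s_{\bar x_{j}}=\tau(x_{j})+O(a)$ for each $j$. After enlarging $C$, each point of $X_{a}$ and its image under $g\circ f$ thus lie in a common simplex of $X_{Ca}$.

The inclusion $X_{a}\subset X_{Ca}$ is therefore homotopic to a map that factors through the contractible space $X'\times\R$. For large $r$ we have $Ca\le b/10$, so this inclusion is also a homotopy equivalence, by Lemma~\ref{lem:scales}. Hence $X_{a}$ is contractible, and so are the other complexes in the stated range.
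\end{proof}

\section{Proofs of Theorems~\ref{thm:chart} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
Let $\eps_{0}=r^{-10}$, with $r$ as in the previous section, and put $\Lambda=\Lambda_{0}$. By Lemma~\ref{lem:global}, $\Lambda$ is nilpotent, it contains $\Gamma(b)$, and its Rips complex $X_{a}$ is contractible.

Let $U$ be the interior of $B_{2}$. If $x,y\in U$ and $\pi(x)=\pi(y)$, lifting the segment from $x$ to $0$ gives a unique $\gamma\in\Gamma(5)$ with $\gamma x=y$. Let $\hat M$ be the quotient of $\Lambda\times U$ by the identifications $(g,\gamma x)\sim(g\gamma,x)$. Local sections of $\pi|_{U}$ show that $[g,x]\mapsto\pi(x)$ is a principal $\Lambda$-covering of $M$. We show that $\hat M$ is contractible.

Each $y\in B_{20a}$ can be written as $\gamma x$ with $x\in U$ and $\gamma\in\Gamma(21a)$. For $g\in\Lambda$, put $\pi_{g}(y)=[g\gamma,x]$. This is a well-defined lift of $\pi$. It is injective, because $\Gamma(b)$ injects into $\Lambda$. Let $\zeta_{g}$ be its inverse. For $\gamma\in\Gamma(a)$ we have $\zeta_{g\gamma}\circ\pi_{g}=\gamma^{-1}$ on $B_{10a}$.

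Given a point $\mu=\sum_{i}\mu_{i}g_{i}$ of $X_{a}$ and $y\in B_{2}$, consider the equation
\[
\sum_{i}\mu_{i}\zeta_{g_{i}}(x)=y.
\]
In the chart $\pi_{g_{j}}$ of any vertex $g_{j}$, the left side differs from the identity of $B_{10a}$ by an $\eps$-Lipschitz map whose value at $0$ has length at most $a$. So there is exactly one solution in $\pi_{g_{j}}(B_{10a})$, and it lies in $\pi_{g_{j}}(B_{3a})$. Since $\pi_{g_{i}}(B_{3a})\subset\pi_{g_{j}}(B_{10a})$, the solution does not depend on $j$. Call it $x(\mu,y)$. It is continuous in $(\mu,y)$.

Take a partition of unity $(\chi_{g})$ subordinate to the open cover $(\pi_{g}(U))$ of $\hat M$. Two of these sets meet only if their indices differ by an element of $\Gamma(5)$. So the partition defines a map $\chi:\hat M\to X_{a}$. For $w\in\hat M$ put $y(w)=\sum_{g}\chi_{g}(w)\zeta_{g}(w)\in B_{2}$. The homotopy
\[
(w,s)\mapsto x\bigl(\chi(w),\,s\,y(w)\bigr),\qquad0\le s\le1,
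\]
is the identity at $s=1$ and factors through $X_{a}$ at $s=0$. Hence $\hat M$ is contractible. It follows that $M$ is aspherical with $\pi_{1}(M)\cong\Lambda$, and \ref{rigid} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=c(\eps_{0})$ from Proposition~\ref{prop:chart}. By Theorem~\ref{thm:chart}, a cover of $M$ of degree at most $|F|$ is homeomorphic to a nilmanifold. So $M$ is aspherical with virtually nilpotent fundamental group, and \ref{rigid} applies.
\end{proof}

\end{document}
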